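# Latent variable graphical model selection for binary data: learning Boltzmann machines with dense hidden units

Claude

*Autonomous unpublished manuscript*

**Abstract.** Only some of the variables in a binary graphical model are observed, and we are told neither how many others there are nor how they act. Can the whole model be recovered efficiently? We study this question for Boltzmann machines whose latent variables are independent given the observed ones. The number of latent variables may be any constant multiple of the number $p$ of observed variables. Each may interact with every observed variable, with weights of either sign, and the graph among the observed variables need not be sparse. We assume that the interaction matrices have bounded spectral norm and that the latent weight vectors are spread out and nearly orthogonal. If linear functions of the variables concentrate, as they do at high temperature, and no variable is almost constant, we recover the number of latent variables and all parameters in polynomial time, to any inverse-polynomial accuracy. At arbitrary temperature, under a moment condition satisfied by random weights, we approximate the weight directions of all but $\varepsilon p$ latent variables in polynomial time, and we recover the entire model in time $p^{O(\log^2p)}$. The main tool is a Bessel inequality for Gibbs measures that requires no mixing or decay of correlations.

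## 1. Introduction and setup

A graph of conditional dependences is a useful summary of high-dimensional data, but it misleads when relevant variables go unmeasured. One would like to count those variables, find out how each of them acts, and separate their effect from the direct interactions among the measured ones.

**Graphical models.** Fully observed Ising models of bounded degree can be learned efficiently [6, 16, 25]. For Gaussian models with latent variables, Chandrasekaran, Parrilo and Willsky [10] decompose the marginal concentration matrix into sparse and low-rank parts by convex optimization. When the latent effects are spread over many observed variables, this recovers the conditional graph and the number of latent variables. The sample requirements of the method are discussed in [20, 26].

Two matters remain. Gaussian latent variables can be mixed by any invertible matrix without changing the observed law, so they cannot be identified individually. Moreover, the method depends on Gaussianity, and [10] closes by asking for consistent methods for categorical data. The basic binary model is the Boltzmann machine [2]. It is usually trained by local search on a nonconvex likelihood, and learning it is hard in the worst case [8].

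**Our setup.** The observed vector $X\in\{\pm1\}^p$ and the latent vector $Z\in\{\pm1\}^h$ have the law
$$P(x,z)\propto\exp\big(\tfrac12x^TJx+b^Tx+x^TWz+\alpha^Tz\big).\tag{1.1}$$
The symmetric matrix $J$ has zero diagonal, and its support is the conditional graph of $X$ given $Z$. Column $w_a$ of $W$ contains the weights of latent variable $a$, which we call a *unit*. The case $J=0$ is the restricted Boltzmann machine. Summing over $z$ gives $P(x)\propto e^{F(x)}$, where
$$F(x)=\tfrac12x^TJx+b^Tx+\sum_{a=1}^h\phi(u_a(x)),\qquad u_a(x)=w_a^Tx+\alpha_a,\qquad\phi=\log\cosh.\tag{1.2}$$
We see independent samples of $X$, and $h$ is unknown. The typical case has $h\asymp p$ and weights of order $p^{-1/2}$. Then $F$ is neither sparse nor a polynomial of bounded degree.

**Contributions.** We show that spread-out latent effects make this model efficiently learnable, including the individual latent variables.

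- Under a concentration condition, $h,J,b,W,\alpha$ are recovered in polynomial time (Theorem 4.1). The latent variables may outnumber the observed ones.
- At every temperature, almost all weight directions are approximated in polynomial time, and the whole model is recovered in quasi-polynomial time (Theorem 4.2).
- These results apply to machines with independent Gaussian weights (Corollary 4.3). The second covers the bipartite Sherrington–Kirkpatrick model in its glassy regime.

The estimator alternates between convex regression and spectral computations. Its analysis rests on Proposition 3.3, which says that a function that is small in $L^2(P)$ has small average derivatives of every fixed order, with no loss in the dimension.

**Related previous work.** Efficient algorithms for restricted Boltzmann machines have relied on sparse or $\ell_1$-bounded interactions. Bresler, Koehler and Moitra [8] and Goel [13] treat ferromagnetic machines of bounded degree. Bresler and Buhai [7] treat machines with few latent variables near each observed one. The closest work is that of Goel, Klivans and Koehler [14], who estimate single-site conditional laws by polynomial regression, as we do in our first step. Their guarantees depend exponentially on $\ell_1$ norms of the weights, which are of order $\sqrt p$ here. We know of no earlier polynomial or quasi-polynomial guarantee for dense machines with $h\asymp p$, even at high temperature.

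Other work treats locally tree-like latent models [3], binary data with Gaussian latent variables [19], convex surrogates for exponential families [23], and a fixed number of units [27]. Dense Ising models without latent variables are learned in [9, 12].

Several ingredients are borrowed. Derivative tensors are used to find the neurons of a network in [11, 15], where the input density is known or derivatives can be queried. Here the density is itself the unknown. Our tensor decomposition step follows the random contraction method of [17, 22]. Proposition 3.3 is a discrete, non-product analogue of familiar bounds for the divergence operator on Gaussian space [18].

**Outline.** Section 2 states the problem and fixes notation. Section 3 gives the conditions and facts behind identifiability. Section 4 describes the estimator and states the main results. Section 5 contains the proofs, and Section 6 discusses what remains open.

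## 2. Problem statement and background

We write $\|\cdot\|$ for the Euclidean norm, $\|\cdot\|_2$ for the spectral norm and $\|\cdot\|_F$ for the Frobenius norm. Constants $C,c$ may depend on the parameters $\beta,\nu$ of Section 3 and on the orders of the tensors involved. Throughout, $p$ is sufficiently large. Convex programs, eigenvectors and one-dimensional integrals are computed to a precision at which their errors are negligible.

### 2.1. Problem statement

Permuting the units, or replacing $(w_a,\alpha_a)$ by $(-w_a,-\alpha_a)$, does not change the law of $X$.

**Definition 2.1.** An estimate is *$\delta$-correct* if it has exactly $h$ units and, after these operations, every entry of $J,b,W,\alpha$ is within $\delta$ of its true value.

For $h=O(p)$, a $\delta$-correct estimate is within $O(p^2\delta)$ of the joint law (1.1) in total variation. Thresholding it recovers the signed conditional graph whenever the nonzero entries of $J$ exceed $2\delta$ in magnitude.

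### 2.2. Local fields and the score

Let $x^S$ be $x$ with the coordinates in $S$ flipped, and let $x^{i\to t}$ be $x$ with coordinate $i$ set to $t$. Put
$$\partial_if(x)=\tfrac12\big(f(x^{i\to1})-f(x^{i\to-1})\big),\qquad\mathcal A_if(x)=\tfrac12\int_{-1}^1f(x^{i\to t})\,dt.$$
Write $\partial_A=\prod_{i\in A}\partial_i$, $\chi_A(x)=\prod_{i\in A}x_i$ and $D_Af=(-2)^{|A|}\chi_A\,\partial_Af$. Then
$$f(x^U)=\sum_{I\subseteq U}D_If(x).\tag{2.1}$$

The *score* $s_i=\partial_iF$ determines the single-site conditional law through $P(x_i\mid x_{-i})\propto e^{x_is_i(x)}$. By (1.2),
$$s_i(x)=b_i+(Jx)_i+\sum_aW_{ia}\,\mathcal A_i[\tanh u_a](x).\tag{2.2}$$
We measure the error of an estimate $\hat s$ by
$$\operatorname{Err}(\hat s)=\sum_i\mathbb E\big[e^{-2|s_i|}(\hat s_i-s_i)^2\big].$$

The *local fields* are the $h$ variables $u_a(X)$ and the $p$ variables $g_i=b_i+(JX)_i+(WZ)_i$. We have $\tanh s_i=\mathbb E[\tanh g_i\mid X_{-i}]$. Concavity of $\tanh$ on $[0,\infty)$ therefore gives $|s_i|\le\mathbb E[\,|g_i|\mid X_{-i}]$, and hence
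$$\mathbb Ee^{s_i^2/\beta^2}\le\mathbb Ee^{g_i^2/\beta^2}.\tag{2.3}$$

### 2.3. Tensors

The symmetric tensor $\partial^jf(x)$ has entries $\partial_{i_1}\cdots\partial_{i_j}f(x)$. Entries with a repeated index vanish. We write $T[v^m]$ for the contraction of $m$ slots of $T$ with a vector $v$.

An *unfolding* of $T$ is a matrix obtained by dividing the slots into two nonempty groups. The norm $\|T\|_u$ is the largest spectral norm of an unfolding. It bounds the Frobenius norm of every *slice*, that is, every subtensor obtained by fixing one index.

We use two facts about matrices indexed by tuples.

- A submatrix of a Kronecker product has norm at most the product of the norms. In particular, the $n$th entrywise power of $M$ has norm at most $\|M\|_2^n$.
- Zeroing the entries at which a given row slot equals a given column slot at most doubles the norm, because those entries form a block-diagonal part.

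## 3. Identifiability

The quadratic part of $F$ disappears from derivatives of order three and higher. We show that these derivatives display the units, and that their averages can be estimated.

### 3.1. Structure between latent and observed variables

Fix $\beta\ge2$ and $\nu\in(0,1/2]$, and set $\xi=p^{-\nu}$. We always assume the following.

**(S)** $\|J\|_2\le\beta$ and $\|W\|_2\le\beta$. For all $i$ and all $a\ne a'$, we have $\|w_a\|\ge1/\beta$, $|W_{ia}|\le\xi$ and $|w_a^Tw_{a'}|\le\xi$.

Let $\omega_a=w_a/\|w_a\|$. Condition (S) implies $\sum_a\omega_a\omega_a^T\preceq\beta^4I$ and $h\le\beta^4p$. Put $l_0=\lceil1/\nu\rceil+1$ and $j_0=2l_0+3$. Gershgorin's theorem, applied to the Gram matrix of the vectors $\omega_a^{\otimes l_0}$, gives
$$\sum_a|v^T\omega_a|^{j-3}\le1+C\xi\qquad(\|v\|=1,\ j\ge j_0).\tag{3.1}$$

Fix a point $x$ and an order $j\ge2$. Let $\Psi(w,u)$ be the tensor $\partial^j$, at $x$, of the function $y\mapsto\phi(u+w^T(y-x))$. Write
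$$\Psi_a=\Psi(w_a,u_a(x)),\qquad\kappa_a=\|w_a\|^j\phi^{(j)}(u_a(x)).$$

**Lemma 3.1.** *Let $\mathcal H$ be a set of units, $T=\sum_{a\in\mathcal H}\Psi_a$ and $\lambda=\max_{a\in\mathcal H}\operatorname{sech}^2u_a(x)$.*

1. *$\|T\|_u\le C\lambda$.*
2. *For $j\ge j_0$ and every unit vector $v$, we have $\|\Psi_a[v^{j-2}]\|_F\le C(|v^T\omega_a|+\xi)^{j-2}$ and*
$$\Big\|T[v^{j-2}]-\sum_{a\in\mathcal H}\kappa_a(v^T\omega_a)^{j-2}\omega_a\omega_a^T\Big\|_F\le C\xi\lambda.\tag{3.2}$$
*In particular, $\|T[\omega_a^{j-2}]-\kappa_a\omega_a\omega_a^T\|_F\le C\xi\lambda$ for $a\in\mathcal H$.*
3. *On the set $\{\|w\|\le\beta,\ \|w\|_\infty\le\xi,\ u\in\mathbb R\}$, the map $\Psi(w,u)-\phi^{(j)}(u)w^{\otimes j}$ is $C\xi$-Lipschitz in Frobenius norm.*

For $j\ge3$, parts 1 and 2 pass to the average $T^{(j)}=\mathbb E\,\partial^jF(X)$, with $\lambda=1$ and with $\kappa_a$ replaced by $\kappa_a^{(j)}=\|w_a\|^j\,\mathbb E\phi^{(j)}(u_a)$.

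### 3.2. Non-Gaussianity of the latent variables

A Gaussian unit would have quadratic $\phi$ and would be invisible in these tensors. A binary unit is visible at some bounded order.

**Lemma 3.2.** *For every $j_1\ge3$ and $R\ge1$ there are $j_2$ and $\gamma,C>0$ such that the following hold, with maxima taken over $j_1\le j\le j_2$.*

1. *If $u$ is random and $\mathbb Ee^{u^2/\beta^2}\le R$, then $\max_j|\mathbb E\phi^{(j)}(u)|\ge\gamma$.*
2. *For real $u$, $\max_j|\phi^{(j)}(u)|\ge\gamma\operatorname{sech}^2u$.*
3. *For $\rho,\rho'\in[1/(2\beta),\beta]$ and real $u,u'$,*
$$\max_j\big|\rho^j\phi^{(j)}(u)-\rho'^j\phi^{(j)}(u')\big|\ge\gamma e^{-C(|u|+|u'|)}\big(|u-u'|+|\rho-\rho'|\big).$$

### 3.3. Conditions on the local fields

A variable that is almost determined by the others reveals little about its parameters. We use one of two conditions to control this.

**(M)** The $p+h$ local fields $g$ satisfy $\sum_g\mathbb Ee^{g^2/\beta^2}\le\beta p$.

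**(C)** The vector $Y=(X,Z)$ satisfies $\mathbb Ee^{v^T(Y-\mathbb EY)}\le e^{\beta\|v\|^2}$ for all $v$, and each coordinate of $Y$ takes each value with probability at least $1/\beta$.

Condition (M) involves no mixing. Condition (C) is stronger. Indeed, a variable with field $g$ equals $\mp1$ with probability at most $\mathbb Ee^{\mp2g}\le Ce^{\mp2\mathbb Eg}$, so (C) bounds $|\mathbb Eg|$. After enlarging $\beta$, every field then satisfies $\mathbb Ee^{g^2/\beta^2}\le2$, and (M) holds. Under either condition, all biases are $O(\sqrt p)$.

### 3.4. A Bessel inequality

**Proposition 3.3.** *Assume (S). Let $\mathcal G$ be a set of indices $k$ with $\mathbb Ee^{s_k^2/\beta^2}\le R$. For every $j\ge1$, every $i\in\mathcal G$ and every function $f$,*
$$\sum_{A\subseteq\mathcal G\setminus\{i\},\ |A|=j}\big(\mathbb E\,\partial_Af\big)^2\le CR\;\mathbb E\big[e^{-2|s_i|}f^2\big].$$

For the uniform measure, this is Bessel's inequality for Fourier coefficients. It runs in the opposite direction to a Poincaré inequality, and bottlenecks in $P$ do not affect it.

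## 4. Consistency of the estimator

### 4.1. The estimator

The estimator knows $\beta$ and $\nu$, and uses fresh samples for each operation.

1. **Regression.** Given a family $\mathcal F$ of functions, let $\hat s_i$ minimize the empirical mean of $\ell(X_if(X))$ over combinations $f$ of the functions $\mathcal A_ig$, $g\in\mathcal F$, with bounded coefficients. The convex loss $\ell$ is defined by $\ell'(t)=-(1+|t|)e^{-t-|t|}$.
2. **Differentiation.** Average the discrete derivatives of $\hat s$ to estimate the tensors $T^{(j)}$.
3. **Search.** Decompose these tensors to obtain a list of candidate directions.
4. **Completion.** Once $\hat s$ is accurate enough, read off the parameters from its derivatives at one sample point.

Initially $\mathcal F$ consists of monomials. Under (C), operations 1–3 are repeated $O(\log p)$ times, each list supplying new functions for the next regression.

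### 4.2. Main results

**Theorem 4.1.** *Assume (S) and (C). For every $K>0$ there is an algorithm that uses $p^C$ samples and time, where $C=C(\beta,\nu,K)$, and returns a $p^{-K}$-correct estimate with probability $1-O(1/p)$.*

**Theorem 4.2.** *Assume (S) and (M). Each of the following holds with probability $1-O(1/p)$.*

1. *For every $\varepsilon>0$, an algorithm using $p^{C(\beta,\nu,\varepsilon)}$ samples and time returns a set of unit vectors. These can be matched to the units so that at most $\varepsilon p$ vectors and $\varepsilon p$ units are unmatched, and each matched pair satisfies $\min_\pm\|v\pm\omega_a\|\le\varepsilon$.*
2. *For every $K>0$, an algorithm using $p^{C\log^2p}$ samples and time, where $C=C(\beta,\nu,K)$, returns a $p^{-K}$-correct estimate.*

Neither theorem assumes that $J$ is sparse, that $W$ has low rank, or that an irrepresentability condition holds.

### 4.3. Scaling regimes

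**Corollary 4.3.** *Fix $\sigma,r>0$. Let $h\le rp$, and let $W$ have independent $N(0,\sigma^2/p)$ entries. Let $J,b,\alpha$ be deterministic, with $\max_i\sum_k|J_{ik}|$, $\|b\|_\infty$ and $\|\alpha\|_\infty$ bounded by a constant.*

1. *For every $\delta>0$ there is $\beta$ such that Theorem 4.2 applies with probability at least $1-\delta$ over $W$.*
2. *If $b=0$, $\alpha=0$ and $\|J\|_2+\sigma(1+\sqrt r)$ is bounded by a constant smaller than $1/2$, then Theorem 4.1 applies with probability tending to one.*

Part 1 places no restriction on the inverse temperature $\sigma$ or on the ratio $r$.

## 5. Proofs

### 5.1. Proofs of Section 3

**Proof of Lemma 3.1.** For complex $|\zeta|\le1$ we have $|\operatorname{sech}^2(u+\zeta)|\le C\operatorname{sech}^2u$. Hence $|\phi^{(N)}(u)|\le CN!\operatorname{sech}^2u$ for $N\ge2$. Flipping $x_i$ changes the field by $-2x_iw_i$, so for distinct indices
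$$\Psi(w,u)_{i_1\dots i_j}=\sum_{n_1,\dots,n_j\ge1}\frac{\phi^{(|n|)}(u)}{n_1!\cdots n_j!}\prod_{l=1}^j(-2x_{i_l})^{n_l-1}w_{i_l}^{n_l}.\tag{5.1}$$
The coefficient is at most $Cj^{|n|}\operatorname{sech}^2u$ in magnitude. The series below all converge geometrically because $\xi\to0$.

Let $W^{(n)}$ have entries $(-2x_i)^{n-1}W_{ia}^n$. The matrix $(W_{ia}^2)$ has row and column sums at most $\beta^2$, so $\|W^{(n)}\|_2\le C(2\xi)^{(n-2)_+}$. Fix $n$, sum over $a$, and ignore distinctness. Every unfolding of the result has the form $M_1\Lambda M_2^T$, where $\Lambda$ is the diagonal matrix of coefficients and $M_1,M_2$ are submatrices of Kronecker products of the $W^{(n_l)}$. Imposing distinctness costs a constant factor by Section 2.3. Summing over $n$ proves part 1.

For the other parts, remove the distinctness constraint by inclusion–exclusion over partitions of the slots. Each resulting term is a tensor product over blocks. Apart from a factor at most $2^N$, a block of total degree $N$ is a diagonal tensor with entries $\pm w_i^N$. The leading term is $\phi^{(j)}(u)w^{\otimes j}$, and every other term has a block with $N\ge2$. A block has Frobenius norm at most $\beta\xi^{N-1}$ and is $N\xi^{N-1}$-Lipschitz in $w$. This proves part 3.

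Now contract $j-2$ slots with $v$, and consider a block with $m$ contracted slots. If the block has a free slot, then $N\ge m+1$ and its norm is at most $\beta\xi^{N-1}$. If it has no free slot, its magnitude is

- $|v^Tw|$ when $N=1$;
- at most $\beta\xi^{N-1}$ when $m=1$ and $N\ge2$;
- at most $\xi^N$ when $m\ge2$.

Thus every block with $N\ge2$ supplies at least $\max(m,1)$ powers of $\xi$. It follows that
$$\big\|\Psi_a[v^{j-2}]-\kappa_a(v^T\omega_a)^{j-2}\omega_a\omega_a^T\big\|_F\le C\xi\,\operatorname{sech}^2(u_a)\,(|v^T\omega_a|+\xi)^{j-3}.$$
Sum over $a$, using (3.1) and $h\xi^{j-3}\le C$, to obtain part 2. ∎

**Proof of Lemma 3.2.** If part 1 failed for all $j_2$ and $\gamma$, tightness would give a random variable $u$ with $\mathbb E\phi^{(j)}(u)=0$ for all $j\ge j_1$. The analytic function $t\mapsto\mathbb E\operatorname{sech}^2(u+t)$ would then be a polynomial. But it is positive and tends to zero at infinity.

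Part 2 follows by the same compactness argument, applied to
$$\operatorname{sech}^2(u+t)/\operatorname{sech}^2u=(\cosh t+\tau\sinh t)^{-2},\qquad\tau=\tanh u.$$
No member of this family with $\tau\in[-1,1]$ is a polynomial.

For part 3, note that $m_j=\rho^j\phi^{(j)}(u)$ is a polynomial in $(\rho,\tau)$. The sequence $(m_j)_{j\ge j_1}$ determines the function $\rho^2\operatorname{sech}^2(u+\rho t)$ up to a polynomial in $t$, and hence determines it exactly, since it vanishes at infinity. The height and location of its peak determine $(\rho,u)$.

Likewise, suppose all $m_j$ have zero derivative in a direction $(\dot\rho,\dot u)$. Then $\dot\rho=\rho(\dot u+\dot\rho t)\tanh(u+\rho t)$ for all $t$, which forces $\dot\rho=\dot u=0$.

By Hilbert's basis theorem, finitely many indices suffice for both conclusions. So for some $j_2$, the map $(m_j)_{j_1\le j\le j_2}$ is an injective immersion on $[1/(2\beta),\beta]\times(-1,1)$. The infimum of its difference quotients on the compact set $|\tau|\le1-\delta$ is a positive semialgebraic function of $\delta$. It is therefore at least $c\delta^C$ [5, Section 2.6]. Take $\delta=e^{-2\max(|u|,|u'|)}$ and use $|u-u'|\le|\tau-\tau'|/\delta$. ∎

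**Proof of Proposition 3.3.** Lemma 3.1 gives $\|\partial^lF(x)\|_u\le C$ for all $x$ and $2\le l\le2j+1$. By (2.1), for sets $Q$ of bounded size,
$$|F(x^Q)-F(x)|\le2\sum_{k\in Q}|s_k(x)|+C.\tag{5.2}$$

A change of variables shows that $\mathbb E\,\partial_Af=\mathbb E[fH_A]$, where
$$H_A(x)=2^{-j}\chi_A(x)\sum_{S\subseteq A}\frac{P(x^S)}{P(x)}.$$
By duality and Cauchy–Schwarz, it suffices to prove, for $\varsigma=\pm1$ and all coefficients $(t_A)$, that
$$\sum_{A,B}t_At_B\,\mathbb E\big[e^{2\varsigma s_i}H_AH_B\big]\le CR\sum_At_A^2.\tag{5.3}$$

*A formula for the Gram matrix.* Let $O=A\cap B$, $A'=A\setminus O$ and $B'=B\setminus O$. Write the subsets in $H_A$ and $H_B$ as $Q\cup U$ and $Q'\cup U'$, with $Q,Q'\subseteq O$, $U\subseteq A'$ and $U'\subseteq B'$. Substituting $x=y^{U\cup U'}$ gives
$$\mathbb E\big[e^{2\varsigma s_i}H_AH_B\big]=4^{-j}\sum_{Q,Q'}\mathbb E_{y\sim P}\Big[\chi_{A'}(y)\chi_{B'}(y)\sum_{U,U'}(-1)^{|U|+|U'|}e^{\Theta(U,U')}\Big],$$
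where
$$\Theta(U,U')=F(y^{U'\cup Q})+F(y^{U\cup Q'})-F(y^{U\cup U'})-F(y)+2\varsigma s_i(y^{U\cup U'}).$$

By (2.1), $\Theta(U,U')=\sum_{I\subseteq U,\,I'\subseteq U'}\Theta_{I,I'}$. For nonempty $I$ and $I'$, the components are
$$\begin{aligned}
\Theta_{\emptyset,\emptyset}&=F(y^Q)+F(y^{Q'})-2F(y)+2\varsigma s_i(y),\\
\Theta_{I,\emptyset}&=D_IF(y^{Q'})-D_IF(y)+2\varsigma D_Is_i(y),\\
\Theta_{\emptyset,I'}&=D_{I'}F(y^{Q})-D_{I'}F(y)+2\varsigma D_{I'}s_i(y),\\
\Theta_{I,I'}&=-D_{I\cup I'}F(y)+2\varsigma D_{I\cup I'}s_i(y).
\end{aligned}$$

*Bounds on the components.* Fix $y,O,Q,Q'$. View $A'$ and $B'$ as increasing tuples with entries outside $O\cup\{i\}$, and view $I,I'$ as sets of positions in them. Each component other than $\Theta_{\emptyset,\emptyset}$ is then a matrix, indexed by the corresponding subtuples and set to zero where they overlap.

These matrices have norm at most $C$. Indeed, $D_{I\cup I'}F$ is part of an unfolding, up to signs and a constant. The remaining terms are bounded sums of slices, once the differences are telescoped over $Q$ or $Q'$. By Section 2.3, the entrywise exponentials $\Gamma_{I,I'}=e^{\Theta_{I,I'}}-1$ also have norm at most $C$.

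*Expansion.* Write $e^{\Theta_{I,I'}}=1+\Gamma_{I,I'}$ and multiply out, as in a Mayer expansion. The alternating sum over $U,U'$ cancels every product that omits a position. Thus
$$\sum_{U,U'}(-1)^{|U|+|U'|}e^{\Theta(U,U')}=e^{\Theta_{\emptyset,\emptyset}}\sum_{\mathcal C}\prod_{(I,I')\in\mathcal C}\Gamma_{I,I'}.$$
Here $\mathcal C$ ranges over families of pairs other than $(\emptyset,\emptyset)$ that cover all positions of $A'$ and $B'$. The number of such families is bounded.

Because $\mathcal C$ is a cover, the subtuples determine $A'$ and $B'$. Each product, as a matrix indexed by $(A',B')$, is therefore a submatrix of $\bigotimes_{\mathcal C}\Gamma_{I,I'}$ and has norm at most $C$. Restricting to disjoint $A',B'$ costs another constant.

By (5.2), the left side of (5.3) is consequently at most
$$C\sum_O\mathbb E\exp\Big(2|s_i|+4\sum_{k\in O}|s_k|\Big)\sum_{A\supseteq O}t_A^2.$$
Hölder's inequality bounds each expectation by $CR$, and each $A$ contains $2^j$ sets $O$. This proves (5.3). ∎

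### 5.2. Proof strategy for the main results

Polynomials of bounded degree approximate the score with small relative error. Proposition 3.3 transfers this accuracy to the tensors $T^{(j)}$, whose decomposition locates most units.

Under (C), a located unit can be approximated much more accurately in the next regression. The error therefore falls by a constant factor in each round, while the degree stays bounded. Under (M) alone, we either stop after one round or use a larger degree. Finally, an inverse-polynomially accurate score determines all parameters.

### 5.3. Estimating the score

For a smooth function $r$ on $[-1,1]^p$, let $\nabla_i$ denote the ordinary partial derivative, and define
$$\mathcal R(r)=\mathbb E\Big[r(X)^2+\sum_i\sup_{|t|\le1}|\nabla_ir(X^{i\to t})|^2\Big].$$

**Lemma 5.1.** *Let $\mathcal F$ contain $1,x_1,\dots,x_p$, and let $q_1,\dots,q_h$ lie in its span. Suppose that $|\mathcal F|$, the supremum norms of its members, the coefficients of the $q_a$, and $1/\delta$ are at most $N$. With $\operatorname{poly}(N)$ samples and time, regression returns $\hat s$, bounded by $\operatorname{poly}(N)$, such that with probability $1-\delta$,*
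$$\operatorname{Err}(\hat s)\le\delta+C\sum_a\mathcal R(\tanh u_a-q_a).$$

*Proof.* We have $0<\ell''\le1$, with $\ell''=1$ on the negative axis. Also $e^s\ell'(s)=e^{-s}\ell'(-s)$. Given $X_{-i}$, the risk $\varrho(y)=\mathbb E[\ell(X_iy)\mid X_{-i}]$ is therefore minimized at $s_i$, and $\tfrac12e^{-2|s_i|}\le\varrho''\le1$. Hence
$$\tfrac14e^{-2|s_i|}(y-s_i)^2\le\varrho(y)-\varrho(s_i)\le\tfrac12(y-s_i)^2.$$

The parameter set has dimension and diameter polynomial in $N$, and the loss has a polynomial Lipschitz constant on it. A net and Hoeffding's inequality give uniform convergence of the empirical risk. Thus $\operatorname{Err}(\hat s)\le\delta+2\mathbb E\|s-\bar s\|^2$, where $\bar s$ is (2.2) with $q_a$ in place of $\tanh u_a$.

Put $r_a=\tanh u_a-q_a$. Then
$$s_i-\bar s_i=\sum_aW_{ia}r_a+\sum_aW_{ia}(\mathcal A_ir_a-r_a).$$
The first sum, as a vector in $i$, has squared norm at most $\beta^2\sum_ar_a^2$. For the second, use Cauchy–Schwarz in $a$, the bound $\sum_aW_{ia}^2\le\beta^2$, and $|\mathcal A_ir_a-r_a|\le2\sup_t|\nabla_ir_a(x^{i\to t})|$. ∎

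**Lemma 5.2.**

1. *For $\epsilon\in(0,1)$, there is a polynomial $q_a$ of degree $k\le C\log^2(2/\epsilon)$, with coefficients at most $p^{O(k)}$, such that $\mathcal R(\tanh u_a-q_a)\le\epsilon\,\mathbb Ee^{u_a^2/\beta^2}$.*
2. *Assume (C), and let $m\ge2$. Suppose a unit vector $v$ is within $d\le1$ of $\pm\omega_a$. There are $\rho,\hat\alpha\in p^{-1}\mathbb Z\cap[-p,p]$ such that, with $\hat u=\rho v^Tx+\hat\alpha$, the function*
$$q_a=\sum_{l<m}\tanh^{(l)}(\hat u)\,(u_a-\hat u)^l/l!$$
*satisfies $\mathcal R(\tanh u_a-q_a)\le C_m(d+p^{-1})^{2m}$.*

*Proof.* For part 1, use $\tanh u=\int_0^\infty\sin(tu)/\sinh(\pi t/2)\,dt$. Truncate the integral at $t_0=C\log(2/\epsilon)$, and replace the sine by its Taylor polynomial of degree $k=C'\beta^2t_0^2$. We have
$$(t_0|u|)^k/k!\le(C\beta t_0/\sqrt k)^ke^{u^2/(4\beta^2)}.$$
For large enough constants, the error and its derivative are thus at most $c\sqrt\epsilon\,e^{u^2/(4\beta^2)}$, with $c$ as small as desired. Compose with $u_a$. Changing one coordinate moves $u_a$ by at most $2$, and the claim follows.

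For part 2, put $\Delta=u_a-\hat u$. Choose $\rho$ and $\hat\alpha$ so that $\|\nabla\Delta\|+|\mathbb E\Delta|\le C(d+p^{-1})$. By (C), every fixed $L^q$ norm of $\Delta$ is $O(d+p^{-1})$.

All derivatives of $\tanh$ are bounded. So the Taylor remainder and its derivative in $\hat u$ are $O(|\Delta|^m)$, and its derivative in $\Delta$ is $O(|\Delta|^{m-1})$. Changing one coordinate moves $\Delta$ by $O(d+p^{-1})$. The chain rule gives the bound. ∎

### 5.4. From the score to the directions

Fix $j\ge j_0$, and let $L$ be the constant bound on $\|T^{(j)}\|_u$ given by Lemma 3.1.

**Lemma 5.3.** *Suppose $\hat s$ is polynomially bounded. With polynomially many samples and evaluations of $\hat s$, one can compute a symmetric tensor $\hat T^{(j)}$ with $\|\hat T^{(j)}\|_u\le L$ such that the following hold with probability $1-p^{-3}$.*

1. *Under (C), $\|\hat T^{(j)}-T^{(j)}\|_F^2\le C\operatorname{Err}(\hat s)+\delta$, for any prescribed inverse-polynomial $\delta$.*
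2. *Under (M), for each constant $R\ge1$, if $\operatorname{Err}(\hat s)\le p/R^2$, then $\|\hat T^{(j)}-T^{(j)}\|_F^2\le Cp/R$. Here $C$ does not depend on $R$.*

*Proof.* Estimate each entry $\mathbb E\,\partial_As_i$ with distinct indices by the empirical mean of $\partial_A\hat s_i$. Symmetrize to obtain $\tilde T$. The sampling error can be made inverse-polynomially small. We will finish by projecting, in Frobenius norm, onto the convex set of symmetric tensors with $\|\cdot\|_u\le L$. This set contains $T^{(j)}$, so the projection cannot increase the error.

Part 1 follows from (2.3) and Proposition 3.3, applied to $f=\hat s_i-s_i$ and summed over $i$.

For part 2, let $\mathcal G$ be the set of all $k$ with $\mathbb Ee^{s_k^2/\beta^2}\le R$. It omits at most $\beta p/R$ indices. By Proposition 3.3, the squared error over tuples from $\mathcal G$ is at most $Cp/R$. Solve the convex program
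$$\min_{y\in[0,1]^p}\sum_iy_i\quad\text{subject to}\quad\sum_{i_2,\dots,i_j}\Big(1-\sum_{l=1}^jy_{i_l}\Big)_+\tilde T_{i_1\dots i_j}^2\le4L^2\quad\text{for all }i_1.$$
Consider the set of indices that either lie outside $\mathcal G$ or have a slice contributing more than $L^2$ to the squared error just bounded. Its indicator is feasible, so the optimum is at most $Cp/R$.

Delete every index with $y_i>1/(2j)$, by setting its entries to zero. At most $Cp/R$ indices are deleted, and every remaining slice has squared norm at most $8L^2$. Each deleted index, and each index outside $\mathcal G$, now contributes $O(L^2)$ to the squared error. The total is at most $Cp/R$. ∎

**Lemma 5.4.** *For $j\ge3$ and $\gamma>0$ there are $\eta_0,C>0$ with the following property. Given a symmetric tensor $T$ of order $j$ with $\|T\|_u\le1$, an algorithm running in time $p^C$ returns a list of unit vectors. For each fixed unit vector $\omega$ satisfying*
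$$\|T[\omega^{j-2}]-\kappa\omega\omega^T\|_2\le\eta\le\eta_0,\qquad|\kappa|\ge\gamma,$$
*the list contains a vector within $C\eta+p^{-1}$ of $\pm\omega$, with probability $1-e^{-p}$.*

*Proof.* Draw a standard Gaussian tensor $G$ of order $j-2$, and let $T[G]$ be the contracted matrix. Write $G=g\,\omega^{\otimes(j-2)}+G^\perp$, where $g$ is standard normal and independent of $G^\perp$.

A Gaussian series $\sum_AG_AT_A$ of symmetric $p\times p$ matrices with $\|\sum_AT_A^2\|_2\le1$ has norm above $t$ with probability at most $2pe^{-t^2/2}$ [24]. The unfolding bound verifies this hypothesis for $T[G]$. Hence $\|T[G^\perp]\|_2\le C\sqrt{\log p}$ with probability at least $1/2$.

Independently, $g\ge C\sqrt{\log p}/\eta_0$ with inverse-polynomial probability. On both events, $T[G]/g$ is within $2\eta_0$ of $\kappa\omega\omega^T$. Its eigenvector of largest absolute eigenvalue is then within $O(\eta_0)$ of $\pm\omega$.

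Starting there, iterate $v\mapsto T[v^{j-1}]/\|T[v^{j-1}]\|$. If $\|v-\omega\|=d$, expansion about $\omega$ gives $T[v^{j-1}]=\kappa\omega+O(\eta+d^2)$. The new distance to $\pm\omega$ is therefore at most $C(\eta+d^2)$. For small $\eta_0$, $O(\log p)$ steps suffice. Repeat the experiment polynomially many times. ∎

We will also use a consequence of (S): every tensor $E$ satisfies
$$\sum_a\|E[\omega_a]\|_F^2\le\beta^4\|E\|_F^2.\tag{5.4}$$

### 5.5. From an accurate score to the parameters

**Proposition 5.5.** *Assume (S) and (M). For every $K>0$ there is $K'$ such that, given $\hat s$ with $\operatorname{Err}(\hat s)\le p^{-K'}$, one further sample and polynomially many operations and evaluations of $\hat s$ yield a $p^{-K}$-correct estimate with probability $1-O(1/p)$.*

*Proof.* Put $K_1=K+3$. Choose $j_1\ge j_0$ so that $p\,\xi^{(j_1-2)/2}\le p^{-K_1-2}$, and take $j_2$ from Lemma 3.2.

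*Derivatives at one point.* For sets $S$ of bounded size, (5.2), Cauchy–Schwarz and (M) give
$$\mathbb E\big|(\hat s_i-s_i)(X^S)\big|=\mathbb E\Big[|\hat s_i-s_i|(X)\,\frac{P(X^S)}{P(X)}\Big]\le C\big(p\operatorname{Err}(\hat s)\big)^{1/2}.$$
Draw a sample $x$. If $K'$ is large, Markov's inequality shows that, with probability $1-O(1/p)$, the derivatives of $\hat s$ determine every $\partial^jF(x)$, $1\le j\le j_2$, to within $p^{-K_1-2}$ in Frobenius norm.

By (M), we may also assume that $\max_a|u_a(x)|\le C\sqrt{\log p}$. In particular, $\operatorname{sech}^2u_a(x)\ge p^{-o(1)}$ for every $a$. We now find the pairs $(w_a,u_a(x))$ one at a time, each to accuracy $p^{-K_1}$.

*Finding a new direction.* Subtract the tensors of the units already found, and let $\mathcal H$ be the set of remaining units. By Lemma 3.1(3), the symmetrized residuals equal $\sum_{a\in\mathcal H}\Psi_a$ up to $Cp^{1-K_1}$.

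Let $\kappa_*$ be the largest $|\kappa_a|$ over $a\in\mathcal H$ and $j_1\le j\le j_2$. If $\mathcal H$ is nonempty, Lemma 3.2(2) gives $\kappa_*\asymp\lambda\ge p^{-o(1)}$. The norms of the residuals therefore reveal whether $\mathcal H$ is empty.

If it is not, normalize each residual $T$ and apply Lemma 5.4. By Lemma 3.1, some output $v$ satisfies $|T[v^j]|\ge(1-C\xi)\kappa_*$. Choose the order and output that maximize this quantity. Then (3.2) gives
$$\sum_{a\in\mathcal H}|v^T\omega_a|^j\ge1-C\xi.$$
By (3.1), some $a\in\mathcal H$ has $(v^T\omega_a)^2\ge1-C\xi$. After changing the sign of that unit if necessary, $\|v-\omega_a\|\le C\sqrt\xi$.

*Refining the unit.* For $\theta=(w,u)$, let $\Gamma(\theta)$ collect the vectors $\Psi(w,u)[v^{j-1}]$, $j_1\le j\le j_2$. Every other unit has $|v^T\omega_{a'}|\le C\sqrt\xi$. By Lemma 3.1(2) and the choice of $j_1$, contracting the original estimates of $\partial^jF(x)$ gives a vector $y$ with
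$$\|y-\Gamma(\theta_*)\|\le p^{-K_1-1},\qquad\theta_*=(w_a,u_a(x)).$$
Errors from earlier units do not enter this bound.

Work on the convex set
$$\mathcal D=\big\{\|w\|\le\beta,\ \|w\|_\infty\le\xi,\ v^Tw\ge1/(2\beta),\ |u|\le C\sqrt{\log p}\big\},$$
which contains $\theta_*$. Write $\Gamma=\Gamma^0+\Gamma^1$, where $\Gamma^0_j(\theta)=\phi^{(j)}(u)(v^Tw)^{j-1}w$. By Lemma 3.1(3), $\Gamma^1$ is $C\xi$-Lipschitz on $\mathcal D$. Moreover,
$$\|\theta-\theta'\|\le p^{o(1)}\|\Gamma^0(\theta)-\Gamma^0(\theta')\|\qquad(\theta,\theta'\in\mathcal D).\tag{5.5}$$
To see this, take inner products with $v$. Lemma 3.2(3) then controls $u$ and $\rho=v^Tw$. Dividing by a coefficient $\phi^{(j)}(u)\rho^{j-1}$ of magnitude at least $p^{-o(1)}$ controls $w$.

Start at any $\theta_0\in\mathcal D$, and choose $\theta_{t+1}$ by minimizing $\|\Gamma^0(\theta)+\Gamma^1(\theta_t)-y\|$ over $\mathcal D$. For fixed $(\rho,u)$ this problem is convex. A polynomial grid in these two variables gives a value at most $p^{-K_1-1}$ above the value at $\theta_*$. By (5.5),
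$$\|\theta_{t+1}-\theta_*\|\le p^{o(1)}\big(\xi\|\theta_t-\theta_*\|+p^{-K_1-1}\big).$$
A bounded number of steps reaches accuracy $p^{-K_1}$.

*The remaining parameters.* The procedure stops after exactly $h$ units. Recover the rest from
$$\alpha_a=u_a(x)-w_a^Tx,\qquad J=\partial^2F(x)-\sum_a\partial^2[\phi(u_a)](x),$$
and then obtain $b$ from (2.2). All errors are $O(p^{2-K_1})$. ∎

### 5.6. Proof of Theorem 4.1

Take $K'$ from Proposition 5.5. Choose $m\ge2$ with $p\xi^{2m}\le p^{-K'-1}$. By Lemma 3.2(1), there is a fixed range of orders $j\ge j_0$ in which every unit has some $|\kappa_a^{(j)}|\ge c$. Let $\epsilon\in(0,1)$ be a constant to be chosen. No constant $C$ in this proof depends on it.

Given a list of unit vectors, let $d_a$ be the distance from $\pm\omega_a$ to the list, capped at $1$. Define
$$\Phi=\sum_a\min(\epsilon,d_a^{2m}).$$
We start with the empty list, for which $\Phi\le h$.

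Let $\mathcal F$ consist of all monomials of degree at most $C\log^2(2/\epsilon)$, together with the functions
$$\tanh^{(l)}(\rho v^Tx+\hat\alpha)\times(\text{a monomial of degree less than }m).$$
Here $l<m$, the vector $v$ ranges over the list, and $\rho,\hat\alpha$ range over the grid of Lemma 5.2. This family has polynomial size. Spurious members of the list do no harm.

For each unit, use the better of the two approximations in Lemma 5.2. Lemma 5.1 gives
$$\operatorname{Err}(\hat s)\le C(\Phi+p\xi^{2m}).\tag{5.6}$$

Compute the tensors of Lemma 5.3(1), and put $\eta_a=\max_j\|(\hat T^{(j)}-T^{(j)})[\omega_a]\|_F$. By (5.4),
$$\sum_a\eta_a^2\le C(\Phi+p\xi^{2m}).$$
Lemma 3.1 gives $\|\hat T^{(j)}[\omega_a^{j-2}]-\kappa_a^{(j)}\omega_a\omega_a^T\|_2\le\eta_a+C\xi$.

Replace the list by the outputs of Lemma 5.4 for the tensors $\hat T^{(j)}/L$. The new distances satisfy $d_a'\le C(\eta_a+\xi)$ for every $a$. If the smallness hypothesis of that lemma fails, this inequality holds anyway, because $d_a'\le1$.

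Since $\min(\epsilon,\eta^{2m})\le\sqrt\epsilon\,\eta^2$, the new potential satisfies
$$\Phi'\le C\sqrt\epsilon\,\Phi+Cp\xi^{2m}.$$
Choose $\epsilon$ so that $C\sqrt\epsilon\le1/2$. After $O(\log p)$ rounds, (5.6) gives $\operatorname{Err}(\hat s)\le p^{-K'}$.

Each round fails with probability $O(p^{-2})$. The size of the list is bounded by the same polynomial in every round, so the total cost is polynomial. Proposition 5.5 completes the proof. ∎

### 5.7. Proof of Theorem 4.2

By (M) and Lemmas 5.1 and 5.2(1), regression on monomials of degree $O(\log^2(2/\epsilon))$ gives $\operatorname{Err}(\hat s)\le C\epsilon p$. For part 2, take $\epsilon=p^{-K'-2}$ and apply Proposition 5.5.

For part 1, we choose three constants in order: a large $R_0$, a small $\eta$, and a smaller $\zeta$. Lemma 3.2(1) supplies $\gamma>0$ and a range of orders $j\ge j_0$ such that every unit with $\mathbb Ee^{u_a^2/\beta^2}\le R_0$ has some $|\kappa_a^{(j)}|\ge\gamma$. Below, $O(\cdot)$ may depend on $R_0$, while $C_\beta$ depends only on $\beta$.

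Using a constant degree and Lemma 5.3(2), obtain tensors whose errors $E^{(j)}=\hat T^{(j)}-T^{(j)}$ satisfy $\|E^{(j)}\|_F^2\le\zeta p$. Call a unit *regular* if $\mathbb Ee^{u_a^2/\beta^2}\le R_0$ and $\|E^{(j)}[\omega_a]\|_F\le\eta$ for all $j$.

Unfold each $E^{(j)}$ with one slot as the row index. Let $V$ be spanned by the left singular vectors whose singular values exceed $\eta$, together with the directions of the irregular units. By (M) and (5.4), both $\dim V$ and the number of irregular units are at most
$$n_0=\beta p/R_0+O(\zeta p/\eta^2).$$

*Testing the candidates.* Run Lemma 5.4 on each tensor. Retain a candidate $v$ if, for some $j$, the number $\hat\kappa=\hat T^{(j)}[v^j]$ satisfies
$$|\hat\kappa|\ge\gamma/2,\qquad\|\hat T^{(j)}[v^{j-2}]-\hat\kappa vv^T\|_2\le C_1\eta.\tag{5.7}$$
For a suitable $C_1=O(1)$, every regular unit has a retained vector within $O(\eta)$ of $\pm\omega_a$.

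Conversely, let $v$ be retained and let $a$ be regular. Apply the matrix in (5.7) to $\omega_a$. Using (3.1), (3.2) and near-orthogonality, we obtain
$$\hat\kappa(v^T\omega_a)\,v=\kappa_a^{(j)}(v^T\omega_a)^{j-2}\omega_a+O(\eta).$$
Projecting orthogonally to $\omega_a$ shows that either $v$ is within $O(\eta)$ of $\pm\omega_a$, or $|v^T\omega_a|=O(\eta)$.

Call $v$ *spurious* if the second alternative holds for every regular unit. For such $v$, the regular units contribute $O(\eta)$ to $\hat T^{(j)}[v^{j-1}]$, by (3.1) and (3.2). The irregular units and $E^{(j)}$ contribute a vector within $O(\eta)$ of $V$. By (5.7), every spurious vector is therefore within $O(\eta)$ of $V$.

*Selecting the output.* Put $\vartheta=1/(4\beta^4+4)$, and scan the retained vectors. Let $\Sigma$ be the sum of $v'v'^T$ over the vectors accepted so far. Accept $v$ if it is farther than $1/2$ from all of them, up to sign, and $v^T(I+\Sigma)^{-1}v\ge\vartheta$. At most one accepted vector is close to any regular unit, and we match the two.

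Suppose $n_1$ spurious vectors are accepted, and let $\Sigma_1$ be their contribution to $\Sigma$. We use a determinant argument as in [1]. Each of them multiplies $\det(I+\Sigma_1)$ by at least $1+\vartheta$. Splitting the space into $V$ and $V^\perp$ gives
$$n_1\log(1+\vartheta)\le\log\det(I+\Sigma_1)\le n_0\log(1+n_1/n_0)+O(\eta^2)\,n_1.$$
For small $\eta$, this implies $n_1\le C_\beta n_0$.

Now let $a$ be regular and unmatched, and consider its retained vector $v$. That vector cannot have been rejected for being close to an accepted one, since the two alternatives above would make the accepted vector a match for $a$. Thus the final $\Sigma$ satisfies
$$\vartheta>v^T(I+\Sigma)^{-1}v\ge\frac{(v^T\omega_a)^2}{1+\omega_a^T\Sigma\omega_a},$$
and so $\omega_a^T\Sigma\omega_a\ge2\beta^4+1$.

Write each matched vector as its unit's direction plus an error. This gives $\Sigma\preceq2\beta^4I+N$, where $N\succeq0$ and $\operatorname{tr}N\le n_1+O(\eta^2p)$. Every unmatched regular unit therefore has $\omega_a^TN\omega_a\ge1$, and there are at most $\beta^4\operatorname{tr}N$ such units.

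At most $C_\beta n_0+O(\eta^2p)$ vectors and units remain unmatched. Choosing $R_0$, then $\eta$, then $\zeta$ makes this at most $\varepsilon p$ and makes every matching error at most $\varepsilon$. ∎

### 5.8. Proof of Corollary 4.3

Standard Gaussian bounds give (S) with $\nu=1/3$, and $\|W\|_2\le\sigma(1+\sqrt r)+o(1)$, with probability tending to one.

For (M) we use a cavity argument; see [9] for related field bounds in fully observed models. Let $P_{-a}$ be the law of $X$ in the machine with unit $a$ removed. It does not depend on $w_a$, and $P\propto P_{-a}\cosh u_a$ with a normalizing constant at least $1$. Hence
$$\mathbb E_Pe^{u_a^2/\beta^2}\le\mathbb E_{P_{-a}}\big[\cosh(u_a)\,e^{u_a^2/\beta^2}\big].$$
For fixed $x$, the field $u_a(x)$ is Gaussian in $w_a$, with bounded mean and variance. The expectation of the right side over $W$ is therefore bounded uniformly for large $\beta$. Removing observed variable $i$ gives the same bound for $g_i$. Markov's inequality proves part 1.

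For part 2 we use the argument of [4]. Let $M$ be the interaction matrix of $Y=(X,Z)$, so that $\gamma_0=2\|M\|_2$ is bounded away from $1$. Replacing $M$ by $M'=M+\|M\|_2I$ does not change the law, and $0\preceq M'\preceq\gamma_0I$.

Let $\tilde Y=M'^{1/2}Y+G$, with $G$ an independent standard Gaussian vector. Given $\tilde Y$, the coordinates of $Y$ are independent, and their mean vector is a $\sqrt{\gamma_0}$-Lipschitz function of $\tilde Y$. The density of $\tilde Y$ is $(1-\gamma_0)$-strongly log-concave.

The Poincaré inequality for such densities gives $\operatorname{Cov}(Y)\preceq(1-\gamma_0)^{-1}I$, whatever the biases. These covariances are the Hessians of $v\mapsto\log\mathbb Ee^{v^TY}$, which proves the concentration bound in (C). With zero biases, every coordinate is symmetric. ∎

## 6. Discussion

For binary data, spread-out latent variables can be counted and individually recovered, along with an arbitrary conditional graph of bounded spectral norm. This remains true when the latent variables outnumber the observed ones, and approximate recovery takes polynomial time at every temperature.

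Three limitations remain. First, we do not prove recovery of the *entire* model in polynomial time under (M) alone. Our iteration uses (C) to turn a small error in a weight vector into a small error in its field, and this step can fail at low temperature. Second, the polynomial exponents are large and depend on $\beta$. We have not determined the optimal sample size, and we make no claim of practical efficiency. Third, the model (1.1) has no interactions among its latent variables. Such interactions can be removed by a change of basis in Gaussian models, but in binary models they define a larger class, which includes deep Boltzmann machines [21]. Learning that class remains open.
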